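\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\title[The critical Allard condition in all dimensions]{Bi-Lipschitz Regularity of Varifolds with the Critical Allard Condition in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an integral $m$-varifold in the unit ball, $m\ge2$, whose support contains the origin. Suppose its mass is at most $(1+\delta)\omega_m$ and its mean curvature has $L^m$ norm at most $\varepsilon$, with $\delta,\varepsilon$ small. We prove that in a smaller ball the support is a $W^{2,m}$ disk with bi-Lipschitz constant $1+C(\delta+\varepsilon^2)$. This extends a theorem of Bi and Zhou from $m=2$ to every dimension. The rate is optimal, and integrality cannot be replaced by a lower bound on the density.
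\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $2\le m<n$. Let $V=\underline v(\Sigma,\theta)$ be a rectifiable $m$-varifold in the open unit ball $B_1\subset\R^n$, with weight $\mu$ and support $\Sigma$. Write $P(x)$ for the orthogonal projection onto its approximate tangent plane. The generalized mean curvature $H$ is characterized by
\[
\int\dv_PX\,d\mu=-\int X\cdot H\,d\mu,\qquad X\in C_c^1(B_1,\R^n).
\]
Suppose that $\theta\ge1$, $0\in\Sigma$, and $\mu(B_1)$ is close to the volume $\omega_m$ of the unit disk. If $H$ is small in $L^p$ with $p>m$, then $\Sigma$ is a $C^{1,1-m/p}$ graph near the origin by Allard's theorem \cite{All}, and a $W^{2,p}$ graph by Duggan's \cite{Dug}. At the scale invariant exponent the hypothesis becomes the \emph{critical Allard condition}
\begin{equation}\label{allard}
0\in\Sigma,\qquad \mu(B_1)\le(1+\delta)\omega_m,\qquad \|H\|_{L^m(\mu)}\le\varepsilon,
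\end{equation}
and $\Sigma$ need no longer be a Lipschitz graph.

For $m=2$, Zhou \cite{Z} proved bi-H\"older regularity when $H$ is perpendicular to $\Sigma$. For integral $2$-varifolds, Bi and Zhou \cite{BZ} then constructed a conformal $W^{2,2}$ parameterization whose bi-Lipschitz constant tends to $1$ at an unspecified rate. They later obtained explicit rates for complete surfaces with density close to one at infinity \cite{BZ2}; see also \cite{RS} for global consequences. For $m\ge3$ the best result we know is bi-H\"older regularity. As pointed out in \cite{BZ,BZ3}, it follows from the work of Menne \cite{M1,M2} and Reifenberg \cite{Rei}.

We prove bi-Lipschitz regularity in every dimension and codimension, with the optimal dependence on $\delta$ and $\varepsilon$.

\begin{theorem}\label{main}
For each $\lambda\in(0,1)$ there are $\varepsilon_0,C>0$, depending only on $m,n,\lambda$, with the following property. Let $V$ be an integral $m$-varifold satisfying \eqref{allard} with $0<\delta,\varepsilon\le\varepsilon_0$, and put $\kappa=\sqrt\delta+\varepsilon$. Then there is a map $f:D_\lambda\to\Sigma$ with $f(0)=0$ such that:
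\begin{enumerate}
\item $\Sigma\cap B_{\lambda-C\kappa^2}\subset f(D_\lambda)$, and $\theta=1$ almost everywhere on this set;
\item for all $y,y'\in D_\lambda$,
\[
(1-C\kappa^2)|y-y'|\le|f(y)-f(y')|\le(1+C\kappa^2)|y-y'|;
\]
\item the metric $g=\nabla f^T\nabla f$ satisfies $\|g-I\|_{L^\infty}+\|\nabla g\|_{L^m}\le C\kappa^2$;
\item $\|f-\iota\|_{W^{2,m}(D_\lambda)}\le C\kappa$ for a linear isometry $\iota:\R^m\to\R^n$.
\end{enumerate}
If $m=2$, one can also arrange that $g=e^{2w}I$ with
\[
\|w\|_{L^\infty}+\|\nabla w\|_{L^2}+\|\nabla^2w\|_{L^1}\le C\kappa^2 .
\]
\end{theorem}

Taking $m=2$, $\delta=\varepsilon$, and letting $\lambda\to1$ slowly as $\varepsilon\to0$, one recovers \cite[Theorem 1.1]{BZ}. By (4), the second fundamental form of $f(D_\lambda)$ has $L^m$ norm at most $C\kappa$. We show that the rates in (2) and (4) cannot be improved. We also show that the theorem is false in every dimension under Allard's hypothesis $\theta\ge1$ alone. The intermediate case of non-integral varifolds with $\theta\ge1$ and perpendicular mean curvature is not treated here.

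The two-dimensional theory goes back to Toro \cite{T1}, M\"uller and \v Sver\'ak \cite{MS} and H\'elein \cite{Hel}, who assumed an $L^2$ bound on the whole second fundamental form. In even dimensions $m\ge4$, Martino and Rivi\`ere \cite{MR} construct bi-Lipschitz harmonic coordinates when the second fundamental form is small in $W^{m/2-1,2}$, a space strictly smaller than $L^m$. For $m\ge3$ we know of no earlier uniform bi-Lipschitz bound even for smooth submanifolds with second fundamental form small in $L^m$.

There are two difficulties. The first is to find a chart. Isothermal coordinates are not available. The Reifenberg constructions of Toro \cite{T2} and David and Toro \cite{DT} require the squares of the flatness numbers to be summable over scales, and this can fail under \eqref{allard} when $m\ge3$. We instead build an orthonormal frame at every scale and prove that its circulation along any closed chain in $\Sigma$ is small compared with the length of the chain. This is a version of an inequality of Bourgain, Brezis and Mironescu \cite{BBM}, and we adapt Van Schaftingen's proof by slicing \cite{VS}. Minimizing over chains, as in Rockafellar's construction of potentials \cite{Roc}, then gives the chart. Coframes with bounded exterior derivative were used to build charts in \cite{HS,HK}.

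The second difficulty is that no second fundamental form is given. We use the fact that the connection of the frame is quadratic in the tilt. Excess decay with any exponent above $1/2$ therefore controls it; the same threshold appears in \cite{CDS}. An iteration of a theorem of Bourgain and Brezis \cite{BB} then produces coordinates in which $g\in L^\infty\cap W^{1,m}$. In these coordinates the $W^{2,m}$ estimate is a linear problem.

The construction takes place in the following class. It is, up to minor changes, the class of chord-arc varifolds of \cite{BZ}, which is modelled on Semmes' chord-arc surfaces \cite{Sem}.

\begin{definition}\label{flat}
$V$ is \emph{$\eta$-flat} in an open set if for every ball $B(x,r)$ in that set with $x\in\Sigma$ there is an $m$-plane $T_{x,r}$ such that:
\begin{enumerate}
\item[(a)] $|\mu(B(x,r))-\omega_mr^m|\le\eta\,\omega_mr^m$;
\item[(b)] $\Sigma\cap B(x,r)$ lies within $\eta r$ of $x+T_{x,r}$, and $(x+T_{x,r})\cap B(x,r)$ lies within $\eta r$ of $\Sigma$;
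\item[(c)] $\fint_{B(x,r)}|P-T_{x,r}|^2d\mu\le\eta^2$.
\end{enumerate}
\end{definition}

We measure the tilt by
\[
e(x,r)=\min_T\Big(\fint_{B(x,r)}|P-T|^2d\mu\Big)^{1/2},
\]
the minimum being over $m$-planes.

\begin{theorem}\label{tilt}
For each $\lambda\in(0,1)$ there are $\eta,C>0$, depending only on $m,n,\lambda$, with the following property. Let $V$ be integral and $\eta$-flat in $B_1$, with $0\in\Sigma$ and
\[
\|H\|_{L^m(\mu)}+e(0,1)\le\kappa\qquad\text{for some }\kappa\in(0,\eta].
\]
Then there is $f:D_\lambda\to\Sigma$ with $f(0)=0$ satisfying \textup{(1)--(4)} of Theorem \ref{main}.
\end{theorem}

Section \ref{basic} contains flatness and excess decay. The frame is built in Section \ref{frame} and the first chart in Section \ref{chart}. In Section \ref{refined} we improve the chart and prove Theorem \ref{tilt}. In Section \ref{optimal} we bound the tilt by the mass and deduce Theorem \ref{main}. Section \ref{misc} gives the examples and a corollary.

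We write $B(x,r)$ and $D(y,r)$ for open balls in $\R^n$ and $\R^m$, and $B_r$, $D_r$ when the center is $0$. Planes are identified with their orthogonal projections, $T^\perp=I-T$, and matrices carry the Hilbert--Schmidt norm. Constants $c,C$ depend only on $m,n,\lambda$ unless indicated.

\section{Basic properties}\label{basic}

The first lemma is known (see \cite{BZ,M1,M2}). We include a short proof.

\begin{lemma}[Flatness]\label{flatness}
For $\lambda,\eta\in(0,1)$ there is $\varepsilon_0(m,n,\lambda,\eta)>0$ such that every integral varifold satisfying \eqref{allard} with $\delta,\varepsilon\le\varepsilon_0$ is $\eta$-flat in $B_\lambda$.
\end{lemma}

\begin{proof}
We use the compactness theorem for integral varifolds and three further facts from \cite{All}. First, $\mu(B(x,r))\ge cr^m$ if $x\in\Sigma$ and $\|H\|_{L^m(B(x,r))}$ is small \cite[8.3]{All}. Thus, for the sequences below, varifold convergence implies local Hausdorff convergence of the supports. The other two facts follow from the monotonicity formula and the regularity theorem, and concern stationary integral varifolds with $0$ in their support. Such a varifold in $B_1$ with mass at most $\omega_m$ is a multiplicity one disk. There is $\gamma>0$ such that such a varifold in $\R^n$, with mass at most $(1+\gamma)\omega_mR^m$ in $B_R$ for all large $R$, is a multiplicity one plane.

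Suppose that $V_j$ satisfies \eqref{allard} with $\delta_j,\varepsilon_j\to0$, and that (a)--(c) cannot be satisfied on $B(x_j,r_j)\subset B_\lambda$. A subsequence converges to a multiplicity one disk, so $r_j\to0$. Let $s_j$ be the largest $s\in[r_j,(1-\lambda)/2]$ with
\[
\mu_j(\overline B(x_j,s))\ge(1+\gamma)\omega_ms^m,
\]
and let $s_j=r_j$ if there is none. Again $s_j\to0$. Rescale $B(x_j,s_j)$ to $B_1$. The $L^m$ norm of $H$ is unchanged, so a subsequence converges to a stationary integral varifold in $\R^n$. By the third fact it is a multiplicity one plane. Hence, for large $j$, no such $s$ exists, $s_j=r_j$, and (a)--(c) hold on $B(x_j,r_j)$. This is a contradiction.
\end{proof}

Where an integral varifold is $\eta$-flat with $\eta<1$, condition (a) gives $\theta=1$ almost everywhere and $\mu=\Hm\llcorner\Sigma$.

We also recall the Caccioppoli inequality. Let $L=x_0+S$ be an affine $m$-plane, $d_L=\dist(\cdot,L)$ and $\zeta\in C^1_c(B_1)$. Testing with $X=\zeta^2S^\perp(x-x_0)$ gives
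\begin{equation}\label{cacc}
\int\zeta^2|P-S|^2d\mu\le C\int\big(|\nabla\zeta|^2d_L^2+\zeta^2d_L|H|\big)d\mu .
\end{equation}

The next lemma is Allard's excess decay (cf.\ \cite[\S22]{Sim}). We need it with an exponent for $H$ strictly below $m$, even when $m=2$. Put
\[
q=\frac{2m}{m+1},\qquad q'=\frac{2m}{m-1},\qquad h(x,r)=r\Big(\fint_{B(x,r)}|H|^qd\mu\Big)^{1/q}.
\]

\begin{lemma}[Excess decay]\label{decay}
There are $\tau\in(0,1/32)$ and $\eta_1,C>0$, depending only on $m,n$, such that if $V$ is integral and $\eta_1$-flat in $B(x,r)$, $x\in\Sigma$, then
\[
e(x,\tau r)\le\tau^{3/4}e(x,r)+Ch(x,r).
\]
\end{lemma}

\begin{proof}
We choose $\tau$ at the end; the constants $C$ in this proof do not depend on it. If the claim fails, there are varifolds which are $(1/j)$-flat in $B_1$, contain $0$ in their support, and satisfy
\[
e(0,\tau)>\tau^{3/4}e+jh,\qquad e:=e(0,1),\quad h:=h(0,1).
\]
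We omit the index $j$. Since $e(0,\tau)\le C\tau^{-m/2}e$, we have $0<e\to0$ and $h=o(e)$. Let the plane realizing $e$ be $T=\R^m\times\{0\}$, and write $x=(y,z)$, $\pi(x)=y$. The support lies within $o(1)$ of $T$.

\emph{Step 1. Lipschitz approximation.} Let $\mathcal G$ be the compact set of $x\in\Sigma\cap\overline B_{1/2}$ with
\[
\int_{B(x,s)}|P-T|^2d\mu\le\frac{\omega_ms^m}{100}\qquad\text{for all }s\le\tfrac14,
\]
and let $\mathcal B=(\Sigma\cap\overline B_{1/2})\setminus\mathcal G$. The Vitali covering lemma gives $\mu(\mathcal B)\le Ce^2$. For $x\in\mathcal G$ and $s\le1/4$, (c) gives $|T_{x,s}-T|\le1/5$. By (b), $|z-z'|\le|y-y'|$ for $x,x'\in\mathcal G$. So $\mathcal G$ lies in the graph of a $1$-Lipschitz map $u:\R^m\to\R^{n-m}$. By (a), each $x\in\Sigma\cap B_{1/4}$ is within $Ce^{2/m}$ of $\mathcal G$. Hence
\begin{equation}\label{height}
|z-u(y)|\le Ce^{2/m}\qquad\text{on }\Sigma\cap B_{1/4}.
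\end{equation}

Let $y_0\in D_{1/8}\setminus\pi(\mathcal G)$ and $s=\dist(y_0,\pi(\mathcal G))=|y_0-\pi(x)|$, with $x\in\mathcal G$. By (b) on $B_1$ we have $s=o(1)$. By (b) on $B(x,2s)$ there is $x'\in\Sigma\cap B(x,2s)$ with $|\pi(x')-y_0|\le s/2$. Then $\Sigma\cap B(x',s/2)\subset\mathcal B$, so
\[
s^m\le C\mu\big(\mathcal B\cap\pi^{-1}(D(y_0,s))\big).
\]
Covering again, we get $|D_{1/8}\setminus\pi(\mathcal G)|\le Ce^2$. Since $|\nabla u|\le C|P-T|$ almost everywhere on $\pi(\mathcal G)$, it follows that $\int_{D_{1/8}}|\nabla u|^2\le Ce^2$.

\emph{Step 2. Harmonic limit.} Test the first variation with $(0,\varphi(y))$, where $\varphi\in C^1_c(D_{1/8},\R^{n-m})$, cut off in $z$ away from the support. Step 1 gives
\[
\Big|\int\nabla u\cdot\nabla\varphi\,dy\Big|\le C(e^2+h)\|\varphi\|_{C^1}=o(e)\|\varphi\|_{C^1}.
\]
Let $\bar u$ be the mean of $u$ on $D_{1/8}$. Along a subsequence, $(u-\bar u)/e$ converges in $L^2(D_{1/8})$ to a harmonic $v$ with $\|v\|_{W^{1,2}}\le C$. Put $l(y)=\bar u+e\,(v(0)+\nabla v(0)y)$. The Sobolev inequality and the interior estimates for $v$ give
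\[
\|u-l\|_{L^{q'}(D_{1/8})}\le Ce,\qquad\int_{D_{2\tau}}|u-l|^2\le C\tau^{m+4}e^2+o(e^2).
\]
As $u-l$ is $2$-Lipschitz with $L^2$ norm at most $Ce$, we also have $|u-l|\le Ce^{2/(m+2)}$ on $D_{1/8}$.

Let $L$ be the graph of $l$. By \eqref{height}, $d_L\le Ce^{2/(m+2)}$ on $\Sigma\cap B_{2\tau}$. Use this bound on $\mathcal B$, and $d_L\le|u-l|$ on $\mathcal G$. Since $2+2q'/(m+2)\ge q'$ for $m\ge2$, we obtain
\[
\int_{B_{2\tau}}d_L^2\,d\mu\le C\tau^{m+4}e^2+o(e^2),\qquad\int_{B_{2\tau}}d_L^{q'}d\mu\le Ce^{q'}.
\]
Now \eqref{cacc} and H\"older's inequality give
\[
\tau^me(0,\tau)^2\le C\tau^{m+2}e^2+o(e^2)+Ceh.
\]
Thus $e(0,\tau)\le C\tau e+o(e)$, which is a contradiction if $C\tau<\tau^{3/4}$.
\end{proof}

Iterating the lemma in an $\eta_1$-flat ball $B(x,R)$ gives, for $0<t\le R$,
\begin{equation}\label{iterate}
e(x,t)\le C\Big(\frac tR\Big)^{3/4}e(x,R)+C\sum_{k\ge0,\ \tau^kR\ge t}\Big(\frac t{\tau^kR}\Big)^{3/4}h(x,\tau^kR).
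\end{equation}
By H\"older's inequality, $h(x,r)\le C\|H\|_{L^m(\mu)}$ for $r\le R$.

\section{A moving frame on $\Sigma$}\label{frame}

In Sections \ref{frame}--\ref{refined}, $V$ satisfies the hypotheses of Theorem \ref{tilt}. The number $\eta\le\eta_1$ is taken small in terms of $m,n,\lambda$, and the constants $C$ do not depend on $\eta$ or $\kappa$. Let $T_0$ realize $e(0,1)$, and put
\[
\sigma=\frac{1-\lambda}{10},\qquad\lambda_k=\lambda+k\sigma,\qquad\Sigma_k=\Sigma\cap\overline B_{\lambda_k}.
\]
For $\xi\in\Sigma_8$ and $t>0$ define
\[
G(\xi)=1+\frac1\kappa\sup_{s\le2\sigma}\Big(\fint_{B(\xi,s)}|H|^qd\mu\Big)^{1/q},\qquad\beta(\xi,t)=\min\{1,tG(\xi)\}^{3/4}.
\]
Since $q<m$, the maximal theorem gives
\begin{equation}\label{G}
\int_{\Sigma_8}G^md\mu\le C.
\end{equation}
For $s\le2\sigma$ we have $h(\xi,s)\le C\kappa\min\{1,sG(\xi)\}$, and $e(\xi,2\sigma)\le C\kappa$. Splitting the sum in \eqref{iterate} at the radius $1/G(\xi)$, we find
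\begin{equation}\label{ebeta}
e(\xi,t)\le C\kappa\beta(\xi,t)\qquad(\xi\in\Sigma_8,\ t\le2\sigma).
\end{equation}

We now smooth the tangent planes. Let $U=\{(x,t)\in\R^n\times(0,\infty):\dist(x,\Sigma_7)<t/4\}$. Fix $0\le\phi\in C_c^\infty(B_1)$ with $\phi=1$ on $B_{1/2}$. For $(x,t)\in U$ with $t\le\sigma$ put
\[
\bar P(x,t)=\frac{\int\phi((x'-x)/t)P(x')\,d\mu(x')}{\int\phi((x'-x)/t)\,d\mu(x')}.
\]
The denominator is comparable to $t^m$. If $t\le2\sigma/5$, $\xi\in\Sigma_8$ and $|x-\xi|\le4t$, then for every plane $S$,
\[
|\bar P-S|+t|\nabla_{x,t}\bar P|\le C\Big(\fint_{B(\xi,5t)}|P-S|^2d\mu\Big)^{1/2}.
\]
If $2\sigma/5\le t\le\sigma$, then $|\bar P-T_0|+|\nabla_{x,t}\bar P|\le C\kappa$.

Take a smooth cutoff $\chi(t)$ equal to $1$ for $t\le\sigma/2$ and to $0$ for $t\ge\sigma$. The matrix $\chi\bar P+(1-\chi)T_0$ is within $C\eta$ of the Grassmannian. Let $Q(x,t)$ be its nearest point there. Then $Q$ is smooth on $U$, and by \eqref{ebeta},
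\begin{equation}\label{dQ}
t|\nabla_{x,t}Q(x,t)|\le C\kappa\beta(\xi,t)\qquad(\xi\in\Sigma_8,\ |x-\xi|\le4t).
\end{equation}
Moreover, for $x\in\Sigma_7$,
\begin{equation}\label{QT}
|Q(x,t)-T_{x,5t}|\le C\eta\ \ (t\le2\sigma/5),\qquad|Q(x,t)-T_{0,1}|\le C\eta\ \ (t\ge2\sigma/5).
\end{equation}

Fix an $m\times n$ matrix $E_0$ with $E_0E_0^T=I$ and $E_0^TE_0=T_0$. The frame is obtained by parallel transport of $E_0$ from large scales to small ones. Below, $d$ is the exterior derivative in $x$.

\begin{proposition}\label{Eprop}
There is a smooth $E:U\to\R^{m\times n}$ with $EE^T=I$, $E^TE=Q$, and $E=E_0$ for $t\ge\sigma$, such that $\Gamma=(dE)E^T$ satisfies
\begin{equation}\label{structure}
dE=\Gamma E+E\,dQ\,Q^\perp
\end{equation}
and, whenever $\xi\in\Sigma_8$ and $|x-\xi|\le4t$,
\begin{equation}\label{dE}
|\Gamma(x,t)|\le C\kappa^2G(\xi),\qquad t|\nabla_{x,t}E(x,t)|\le C\kappa\beta(\xi,t).
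\end{equation}
\end{proposition}

\begin{proof}
Write $Q'=\partial_tQ$ and solve $\partial_tE=EQ'$ with $E=E_0$ for $t\ge\sigma$. Differentiating $Q^2=Q$ gives
\[
QQ'Q=0,\qquad Q\,dQ\,Q=0,\qquad Q\,(dQ')\,Q=-Q(dQ\,Q'+Q'dQ)Q.
\]
Hence $\partial_t(EQ^\perp)=-(EQ^\perp)Q'Q$, and so $EQ^\perp=0$. Then $\partial_t(EE^T)=2EQ'E^T=0$. This proves $EE^T=I$ and $E^TE=Q$. Differentiating $E=EQ$ gives \eqref{structure}. Finally,
\[
\partial_t\Gamma=2\,dE\,Q'E^T+E\,(dQ')\,E^T=E(dQ\,Q'-Q'dQ)E^T.
\]
Since $\Gamma=0$ for $t\ge\sigma$, \eqref{dQ} yields
\[
|\Gamma(x,t)|\le C\kappa^2\int_t^\infty\min\{1,sG(\xi)\}^{3/2}\frac{ds}{s^2}\le C\kappa^2\min\{t^{-1},G(\xi)\}.
\]
The integral stays bounded as $t\to0$ because $3/4>1/2$. Both bounds in \eqref{dE} follow.
\end{proof}

At Lebesgue points of $P$ we have $Q(x,t)\to P(x)$ as $t\to0$. Integrate \eqref{dQ} and \eqref{dE} in $t$ with $\xi=x$. The limit $E(x)=\lim_{t\to0}E(x,t)$ exists wherever $G(x)<\infty$, and for $\mu$-almost every $x\in\Sigma_7$,
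\begin{equation}\label{limit}
E(x)^TE(x)=P(x),\qquad|E(x,t)-E(x)|+|Q(x,t)-P(x)|\le C\kappa\,(tG(x))^{3/4}.
\end{equation}
Taking $t=\sigma$ gives $\|E-E_0\|_{L^m(\mu\llcorner\Sigma_7)}\le C\kappa$.

Let $x,x'\in\Sigma_7$ with $|x-x'|\le t$, and let $t/2\le t'\le t$. The polygonal path through $(x,t)$, $(x,5t)$, $(x',5t)$, $(x',t')$ lies in $U$. Integrating \eqref{dE} along it gives
\begin{equation}\label{osc}
|E(x,t)-E(x',t')|\le C\kappa\inf_{\xi\in\Sigma_8\cap B(x,t)}\beta(\xi,t).
\end{equation}

\section{Existence of bi-Lipschitz parameterizations}\label{chart}

A \emph{chain} is a finite sequence $x_0,\dots,x_N$ in $\Sigma_7$ with $r_i:=|x_{i+1}-x_i|>0$. It is \emph{closed} if $x_N=x_0$.

\begin{lemma}[Circulation]\label{circ}
There is $K=K(m,n,\lambda)$ such that every closed chain satisfies
\[
\Big|\sum_{i<N}E(x_i,r_i)(x_{i+1}-x_i)\Big|\le K\kappa\sum_{i<N}r_i .
\]
\end{lemma}

\begin{proof}
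Put $L=\sum r_i$ and $p=2m$. Fix a coordinate index $a\in\{1,\dots,n\}$ and let $E_a$ be the $a$-th column of $E$. It suffices to bound $\sum_iE_a(x_i,r_i)(x_{i+1}^a-x_i^a)$.

We first show that $E$ is H\"older continuous on almost every slice $\{x^a=b\}$. Define
\[
S(b)=\int_0^\infty\int_{\Sigma_8\cap\{|\xi^a-b|\le2t\}}\beta(\xi,t)^p\,d\mu(\xi)\,\frac{dt}{t^{m+2}}.
\]
By Fubini's theorem and \eqref{G},
\begin{equation}\label{S}
\int_\R S(b)\,db=4\int_{\Sigma_8}\int_0^\infty\min\{1,tG\}^{3m/2}\frac{dt}{t^{m+1}}\,d\mu=C\int_{\Sigma_8}G^md\mu\le C.
\end{equation}
Suppose $x\in\Sigma_7$, $t\le2$ and $|x^a-b|\le t$. We have $\mu(\Sigma_8\cap B(x,t))\ge ct^m$, and $\beta$ is nondecreasing in $t$. Keeping only the scales in $[t,2t]$ in the definition of $S$, we see that the infimum in \eqref{osc} is at most $C(tS(b))^{1/p}$.

Now let $x,x'\in\Sigma_7$ and $t,t'\le2$ satisfy $|x^a-b|\le t$ and $|x'^a-b|\le t'$. Put $R=\max\{t,t',|x-x'|\}\le2$. Apply \eqref{osc} at the scales $2^{-k}R$ to go from $(x,t)$ to $(x,R)$, then to $(x',R)$, and then to $(x',t')$. Summing the geometric series gives
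\begin{equation}\label{holder}
|E(x,t)-E(x',t')|\le C\kappa\,(R\,S(b))^{1/p}.
\end{equation}

Let $s_i(b)=\mathbf 1_{\{x_{i+1}^a>b\}}-\mathbf 1_{\{x_i^a>b\}}$. Then
\[
\sum_iE_a(x_i,r_i)(x_{i+1}^a-x_i^a)=\int_\R\sum_is_i(b)E_a(x_i,r_i)\,db .
\]
The nonzero numbers $s_i(b)$ alternate in sign. Since the chain is closed, there is an even number $2k(b)$ of them, and $\int2k(b)\,db\le L$. Pair the first with the second, the third with the fourth, and so on. If $s_i(b)\ne0$, then $|x_i^a-b|\le r_i$. So \eqref{holder} applies to each pair $i<j$, with $R\le r_i+\dots+r_j$. Different pairs use disjoint parts of the chain, so these lengths add up to at most $L$. By concavity,
\[
\Big|\sum_is_i(b)E_a(x_i,r_i)\Big|\le C\kappa\,S(b)^{1/p}\,k(b)^{1-1/p}L^{1/p}.
\]
By H\"older's inequality and \eqref{S}, the integral of the right side is at most $C\kappa L$.
\end{proof}

\begin{proposition}\label{Phi}
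There is $\Phi:\Sigma_7\to\R^m$ with $\Phi(0)=0$ such that
\begin{equation}\label{affine}
|\Phi(x')-\Phi(x)-E(x,r)(x'-x)|\le C\kappa r,\qquad r=|x'-x|>0.
\end{equation}
The map $\Phi$ is $(1+C\eta)$-bi-Lipschitz, and its image contains $D_{\lambda_6}$.
\end{proposition}

\begin{proof}
Let $E^j$ be the $j$-th row of $E$, and set
\[
\Phi^j(x)=\inf\sum_i\big(E^j(x_i,r_i)(x_{i+1}-x_i)+K\kappa r_i\big),
\]
the infimum being over chains from $0$ to $x$ (the trivial chain is allowed for $x=0$). By Lemma \ref{circ} the sum is nonnegative on closed chains. Therefore $\Phi^j(0)=0$ and $\Phi^j$ is finite. Adding one step to a chain gives
\[
\Phi^j(x')-\Phi^j(x)\le E^j(x,r)(x'-x)+K\kappa r.
\]
Exchange $x$ and $x'$, and note that $|E(x,r)-E(x',r)|\le C\kappa$ by \eqref{osc}. This proves \eqref{affine}. By \eqref{QT} and (b), the number $|E(x,r)(x'-x)|=|Q(x,r)(x'-x)|$ lies between $(1-C\eta)r$ and $r$. So $\Phi$ is $(1+C\eta)$-bi-Lipschitz.

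By \eqref{dE} we have $r|E(0,r)-E_0|\le C\kappa$, so $|\Phi(x)-E_0x|\le C\kappa$. Let $y\in D_{\lambda_6}$ and $\rho=\dist(y,\Phi(\Sigma_7))=|y-\Phi(x)|$, with $x\in\Sigma_7$. Condition (b) on $B_1$ gives $\rho\le C\eta$, and hence $|x|\le\lambda_6+C\eta$. Suppose $\rho>0$. By \eqref{QT} and (b), the point $x+E(x,\rho)^T(y-\Phi(x))$ is within $C\eta\rho$ of some $x'\in\Sigma_7$. Then $\rho/2\le|x'-x|\le2\rho$, and \eqref{affine} and \eqref{osc} give $|\Phi(x')-y|\le C\eta\rho<\rho$. This contradiction shows that $\rho=0$.
\end{proof}

Thus $f_0=\Phi^{-1}:D_{\lambda_6}\to\Sigma$ is a bi-Lipschitz parameterization of a relatively open subset of $\Sigma$ containing $\Sigma\cap B_{\lambda_5}$.

\section{Refined estimates of the parameterization}\label{refined}

We identify $\R^m$-valued $1$-forms with $m\times m$ matrix fields. Define the coframe $\vartheta=E(f_0)\,df_0$ on $D_{\lambda_6}$. The range of $\nabla f_0$ is the tangent plane almost everywhere, so \eqref{limit} gives $\nabla f_0=E(f_0)^T\vartheta$.

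\begin{lemma}\label{coframe}
$\|\vartheta-I\|_{L^\infty}\le C\kappa$ and $\|d\vartheta\|_{L^m}\le C\kappa^2$.
\end{lemma}

\begin{proof}
For the first bound, let $r\to0$ in \eqref{affine} at a point where $f_0$ is differentiable and $G\circ f_0$ is finite. For the second, put $\vartheta_t=E(f_0,t)\,df_0$. The coefficient $E(f_0,t)$ is Lipschitz, so by \eqref{structure},
\[
d\vartheta_t=f_0^*\Gamma\wedge\vartheta_t+E\,f_0^*(dQ)\wedge Q^\perp df_0 .
\]
We have $|Q^\perp\nabla f_0|\le C|P-Q|$. Hence \eqref{dQ}, \eqref{dE} and \eqref{limit} give
\[
|d\vartheta_t|\le C\kappa^2\big(G+t^{1/2}G^{3/2}\big)\circ f_0 .
\]
As $t\to0$, $\vartheta_t\to\vartheta$ boundedly almost everywhere, and the second term tends to zero in $L^1$ by \eqref{G}. So $d\vartheta$ is a function with $|d\vartheta|\le C\kappa^2G\circ f_0$.
\end{proof}

Put $\|Y\|_{\mathcal A}=\|Y\|_{L^\infty}+\|\nabla Y\|_{L^m}$. This norm is submultiplicative on matrix fields. Up to constants, it is invariant under composition with bi-Lipschitz maps.

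\begin{theorem}[Bourgain--Brezis {\cite[Theorem 5]{BB}}]\label{BBthm}
For every closed $2$-form $\Omega\in L^m(\R^m)$, $m\ge2$, there is a $1$-form $Y$ with $dY=\Omega$ and $\|Y\|_{\mathcal A}\le C(m)\|\Omega\|_{L^m}$.
\end{theorem}

One application of this theorem is not enough, because the differentials of the current coordinates are merely bounded. We therefore apply it repeatedly, changing coordinates each time.

\begin{proposition}\label{good}
There is a $(1+C\eta)$-bi-Lipschitz map $f:D_{\lambda_4}\to\Sigma$ with $f(0)=0$, whose image is relatively open and contains $\Sigma\cap B_{\lambda_3}$, such that
\[
\nabla f=E(f)^TZ,\qquad\|Z-I\|_{\mathcal A}\le C\kappa^2,
\]
for an $m\times m$ matrix field $Z$.
\end{proposition}

\begin{proof}
We first extend $\vartheta$ to $\R^m$. By the $L^m$ Poincar\'e lemma on a ball \cite{IL}, $d\vartheta=d\alpha$ on $D_{\lambda_6}$ with $\|\alpha\|_{L^m}\le C\kappa^2$. Choose $\zeta\in C_c^\infty(D_{\lambda_6})$ equal to $1$ on $D_{\lambda_5}$, and put $\Omega=d(\zeta\alpha)$. Then $\|\Omega\|_{L^m}\le C\kappa^2$. Theorem \ref{BBthm}, applied to each component, gives $Y$ with $dY=\Omega$ and $\|Y\|_{L^\infty}\le C\kappa^2$. On $D_{\lambda_5}$ the form $\vartheta-dy-Y$ is closed, so it equals $du$ for a $C\kappa$-Lipschitz map $u$. Extend $u$ to $\R^m$ with the same Lipschitz constant and set $\tilde\vartheta=dy+du+Y$. Then
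\[
\tilde\vartheta=\vartheta\text{ on }D_{\lambda_5},\qquad\|\tilde\vartheta-I\|_{L^\infty}\le C\kappa,\qquad d\tilde\vartheta=\Omega .
\]

Start from $\Psi_0=\mathrm{id}$. Suppose that $\Psi_k:\R^m\to\R^m$ satisfies $|\nabla\Psi_k-I|\le1/2$, so that it is a bi-Lipschitz homeomorphism. Apply Theorem \ref{BBthm} to $(\Psi_k^{-1})^*\Omega$ and pull the result back by $\Psi_k$. We get a matrix field $Y_k$ with
\[
d(Y_k\,d\Psi_k)=\Omega,\qquad\|Y_k\|_{\mathcal A}\le C\kappa^2,
\]
where $C$ does not depend on $k$. The form $\tilde\vartheta-Y_kd\Psi_k$ is closed, so we may define $\Psi_{k+1}$ by
\[
d\Psi_{k+1}=\tilde\vartheta-Y_k\,d\Psi_k,\qquad\Psi_{k+1}(0)=0.
\]
Then $|\nabla\Psi_{k+1}-I|\le C\kappa\le1/2$, and the induction continues.

By construction $\nabla\Psi_k=W_k\tilde\vartheta+R_k$, where
\[
W_0=0,\quad W_{k+1}=I-Y_kW_k,\qquad R_0=I,\quad R_{k+1}=-Y_kR_k .
\]
Hence $\|W_k-I\|_{\mathcal A}\le C\kappa^2$ for $k\ge1$, and $R_k\to0$ in $L^\infty$. Along a subsequence, $\Psi_k\to\Psi$ locally uniformly and $W_k\to W$ weakly$^*$ in $L^\infty$. The limits satisfy
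\[
\nabla\Psi=W\tilde\vartheta,\qquad\|W-I\|_{\mathcal A}\le C\kappa^2,\qquad|\nabla\Psi-I|\le C\kappa .
\]
We have $\Psi^{-1}(D_{\lambda_4})\subset D_{\lambda_5}$. Take $f=f_0\circ\Psi^{-1}$ and $Z=W^{-1}\circ\Psi^{-1}$.
\end{proof}

The next lemma turns a bound on the metric into a bound of the same order on Euclidean distances.

\begin{lemma}\label{korn}
Let $0<\rho<R\le1$ and $F\in W^{2,m}(D_R,\R^N)$. Suppose that
\[
\|\nabla F^T\nabla F-I\|_{L^\infty}\le\nu^2,\qquad\|\nabla^2F\|_{L^m}\le\nu\le\tfrac12 .
\]
Then, for $y,y'\in D_\rho$ and with $C=C(m,N,R-\rho)$,
\[
\big||F(y)-F(y')|-|y-y'|\big|\le C\nu^2|y-y'| .
\]
\end{lemma}

\begin{proof}
The upper bound follows by integration along segments. For the lower bound, choose a ball $D\subset D_R$ of radius at most $C|y-y'|$ whose closure contains $y$ and $y'$. One can take the ball with diameter $[y,y']$ if $|y-y'|\le R-\rho$, and $D_\rho$ otherwise. By the Sobolev--Poincar\'e inequality and the first hypothesis, there is a linear isometry $\iota$ with $\fint_D|\nabla F-\iota|^{4m}\le C\nu^{4m}$. The map $\varphi=\iota^TF-\mathrm{id}$ satisfies
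\[
2\sym\nabla\varphi=(\nabla F^T\nabla F-I)-(\nabla F-\iota)^T(\nabla F-\iota).
\]
So $(\fint_D|\sym\nabla\varphi|^{2m})^{1/2m}\le C\nu^2$. By Korn's inequality in $L^{2m}$ and Morrey's inequality, there is a skew matrix $A$ with
\[
|\varphi(y)-\varphi(y')-A(y-y')|\le C\nu^2|y-y'|.
\]
Taking the inner product with $y-y'$ eliminates $A$ and gives
\[
(F(y)-F(y'))\cdot\iota(y-y')\ge(1-C\nu^2)|y-y'|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tilt}]
Take $f$ from Proposition \ref{good} and put $\iota=E_0^T$. Since $g=Z^TZ$, (3) holds. Also $\|\nabla f-\iota\|_{L^m}\le C\kappa$, because $\|E-E_0\|_{L^m}\le C\kappa$.

The first variation formula extends to compactly supported Lipschitz fields by mollification. If $\varphi$ is Lipschitz with compact support in $D_{\lambda_4}$, then $\varphi\circ f^{-1}$ extends to such a field, vanishing on the rest of $\Sigma$. As $\mu=\Hm\llcorner\Sigma$, we obtain
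\[
\dv(a\nabla f)=\mathsf H,\qquad a=\sqrt{\det g}\;g^{-1},\qquad\mathsf H=\sqrt{\det g}\;H\circ f .
\]
Here $\|a-I\|_{\mathcal A}\le C\kappa^2$ and $\|\mathsf H\|_{L^m}\le C\kappa$.

Let $\Delta_s$ be the difference quotient with step $s$ in the coordinate direction $\mathbf e_k$. On $D_{\lambda_3}$ the Lipschitz map $v=\Delta_s(f-\iota)$ solves
\[
\dv\big(a(\cdot+s\mathbf e_k)\nabla v\big)=\dv\Xi,\qquad\Xi=\mathbf e_k\otimes\int_0^1\mathsf H(\cdot+ts\mathbf e_k)\,dt-(\Delta_sa)\nabla f .
\]
Since $\nabla f$ is bounded, $\|\Xi\|_{L^m}+\|v\|_{L^m}\le C\kappa$ uniformly for small $s$. For coefficients sufficiently close to $I$ in $L^\infty$, Meyers' interior estimate \cite{Mey} states that
\[
\|\nabla v\|_{L^m(D_{\lambda_2})}\le C\big(\|\Xi\|_{L^m(D_{\lambda_3})}+\|v\|_{L^m(D_{\lambda_3})}\big).
\]
Letting $s\to0$ gives $\|\nabla^2f\|_{L^m(D_{\lambda_2})}\le C\kappa$. Together with $f(0)=0$ and the Sobolev embedding, this proves (4).

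Lemma \ref{korn} now gives (2), even on $D_{\lambda_1}$. Finally, each $x\in\Sigma\cap B_\lambda$ equals $f(y)$ for some $y\in D_{\lambda_1}$, and then $|y|\le(1+C\kappa^2)|x|$. This proves (1).
\end{proof}

\section{Optimal estimates}\label{optimal}

It remains to control the tilt by the mass. Write $x^\perp=P(x)^\perp x$. The monotonicity formula bounds $x^\perp$, and we use this bound to carry a height estimate outwards from a small ball. Radial estimates of this kind appear in \cite{Sim2}.

\begin{proposition}\label{mass}
Let $V$ be integral and satisfy \eqref{allard} with $0<\delta,\varepsilon\le\varepsilon_0(m,n)$. Then
\[
\Lambda:=\min_T\int_{B_1}|T^\perp x|^2d\mu\le C(m,n)(\delta+\varepsilon^2).
\]
\end{proposition}

\begin{proof}
Let $\eta$ be the constant of Theorem \ref{tilt} for $\lambda=1/2$. By Lemma \ref{flatness} we may assume that $V$ is $\eta/2$-flat in $B_{1/2}$ and that $\varepsilon\le\eta/2$. Let $s\le1/8$ be a parameter. Only the constants written $C_s$ depend on it. By \eqref{cacc}, $e(0,1/2)^2\le C(\Lambda+\varepsilon^2)$. So by \eqref{iterate}, the number $\kappa_s=\varepsilon+e(0,4s)\le\eta$ satisfies
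\begin{equation}\label{ks}
\kappa_s^2\le Cs^{3/2}\Lambda+C\varepsilon^2 .
\end{equation}
Apply Theorem \ref{tilt} in $B_{4s}$, after rescaling, and let $T$ be the range of $\iota$. We get
\begin{equation}\label{inner}
\begin{gathered}
\mu(B_s)\ge(1-C\kappa_s^2)\omega_ms^m,\qquad\sup_{\Sigma\cap B_s}|T^\perp x|\le C\kappa_ss,\\
\int_{B_s}|x^\perp|^2d\mu\le C\kappa_s^2s^{m+2}.
\end{gathered}
\end{equation}
The last bound uses $|x^\perp|\le|T^\perp x|+|P-T||x|$.

The monotonicity identity \cite[\S17]{Sim} gives
\[
\int_{B_1\setminus B_s}\frac{|x^\perp|^2}{|x|^{m+2}}\,d\mu\le\mu(B_1)-\frac{\mu(B_s)}{s^m}+s^{-m}\int_{B_1}|x\cdot H|\,d\mu .
\]
The mean curvature of an integral varifold is perpendicular \cite[5.8]{Bra}, so $x\cdot H=x^\perp\cdot H$. Also $\|H\|_{L^2}\le C\varepsilon$. By \eqref{inner} and Young's inequality,
\begin{equation}\label{J}
J:=\int_{B_1\setminus B_{s/2}}\frac{|x^\perp|^2}{|x|^{m+2}}\,d\mu\le C(\delta+\kappa_s^2)+C_s\varepsilon^2 .
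\end{equation}

Put $F(x)=|T^\perp x|^2/|x|^2$. Then $0\le F\le1$, $\nabla F\cdot x=0$ and $|\nabla F|\le2\sqrt F/|x|$. Let $\psi:[0,1]\to[0,1]$ be smooth, with $\psi=0$ on $[0,s/2]$, $\psi(r)=1-r$ on $[s,1]$, and $|\psi'|\le C/s$. The field $X=\psi(|x|)F|x|^{-m}x$ is admissible by approximation, since $\psi(1)=0$. We compute
\[
\dv_PX=\psi'F\,\frac{|x|^2-|x^\perp|^2}{|x|^{m+1}}+m\psi F\frac{|x^\perp|^2}{|x|^{m+2}}-\psi\frac{\nabla F\cdot x^\perp}{|x|^m}.
\]
On $\Sigma\cap(B_s\setminus B_{s/2})$ we have $F\le C\kappa_s^2$. Hence $J'=\int_{B_1\setminus B_{s/2}}F|x|^{1-m}d\mu$ satisfies
\begin{align*}
J'&\le C\kappa_s^2+CJ+C\int_{B_1\setminus B_{s/2}}\Big(\frac{\sqrt F\,|x^\perp|}{|x|^{m+1}}+\frac{|x^\perp||H|}{|x|^m}\Big)d\mu\\
&\le C\kappa_s^2+CJ+C(J'J/s)^{1/2}+C_s\varepsilon J^{1/2}.
\end{align*}
Therefore $J'\le C\kappa_s^2+CJ/s+C_s\varepsilon^2$. By \eqref{inner}, $\Lambda\le J'+C\kappa_s^2$. Combining this with \eqref{J} and \eqref{ks},
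\[
\Lambda\le Cs^{1/2}\Lambda+C_s(\delta+\varepsilon^2).
\]
Choose $s$ with $Cs^{1/2}\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\lambda'=\sqrt\lambda$. By Lemma \ref{flatness}, $V$ is as flat as we wish in $B_{\lambda'}$. By Proposition \ref{mass} and \eqref{cacc}, $e(0,\lambda')\le C\kappa$. Rescale $B_{\lambda'}$ to $B_1$ and apply Theorem \ref{tilt} with $\lambda'$ and $C\kappa$ in place of $\lambda$ and $\kappa$. This gives (1)--(4).

Now let $m=2$. We pass to conformal coordinates by the moving frame method of \cite{Hel}. Apply what we have proved with $\lambda_3$ in place of $\lambda$. The columns $\mathbf t_1,\mathbf t_2$ of $\nabla f\,g^{-1/2}$ are orthonormal, and $\|\nabla\mathbf t_j\|_{L^2}\le C\kappa$. Put
\[
\vartheta=(\mathbf t_1+i\mathbf t_2)\cdot df,\qquad\alpha=\mathbf t_2\cdot d\mathbf t_1,
\]
so that $d\vartheta=-i\alpha\wedge\vartheta$. Let $*$ be the Hodge star of $g$, and solve
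\[
d*dw=d\mathbf t_2\wedge d\mathbf t_1,\qquad w\in W_0^{1,2}(D_{\lambda_3}).
\]
Wente's inequality holds for uniformly elliptic operators with measurable coefficients \cite{CL}, and gives
\[
\|w\|_{L^\infty}+\|\nabla w\|_{L^2}\le C\|\nabla\mathbf t_1\|_{L^2}\|\nabla\mathbf t_2\|_{L^2}\le C\kappa^2.
\]
The form $\alpha-*dw$ is closed. Write it as $d\phi$, where $\phi$ has mean zero; then $\|\phi\|_{W^{1,2}}\le C\kappa$. Since $(dw+i*dw)\wedge\vartheta=0$, the form $e^{-w+i\phi}\vartheta$ is closed. Write it as $d\Psi$ with $\Psi(0)=0$. Then
\[
\nabla\Psi^T\nabla\Psi=e^{-2w}g,\qquad\|\Psi-\mathrm{id}\|_{W^{2,2}}\le C\kappa .
\]
By Lemma \ref{korn}, $\Psi$ is $(1+C\kappa^2)$-bi-Lipschitz on $D_{\lambda_2}$. By invariance of domain, $\Psi(D_{\lambda_2})\supset D_{\lambda_1}$. So $f\circ\Psi^{-1}$ satisfies (1)--(4) and has metric $e^{2\hat w}I$, where $\hat w=w\circ\Psi^{-1}$.

In the new coordinates $\Delta\hat w$ is a sum of Jacobians of functions whose gradients have $L^2$ norm at most $C\kappa$. Extend these functions to $\R^2$. By \cite{CLMS}, there is a solution $w_0$ of the same equation with $\|w_0\|_{L^\infty}+\|\nabla^2w_0\|_{L^1}\le C\kappa^2$. On $D_{\lambda_1}$ the difference $\hat w-w_0$ is harmonic and bounded by $C\kappa^2$. Hence $\|\nabla^2\hat w\|_{L^1(D_\lambda)}\le C\kappa^2$.
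\end{proof}

\section{Miscellaneous}\label{misc}

We first show that the rates are optimal.

\begin{proposition}
For all small $\delta,\varepsilon>0$ there is a smooth $\Sigma$ satisfying \eqref{allard} with the following properties, where $\kappa=\sqrt\delta+\varepsilon$. Every bi-Lipschitz map of $\Sigma\cap B_{\lambda/2}$ into $\R^m$ has constant at least $1+c\kappa^2$, and $\Sigma\cap B_{\lambda/2}$ is not contained in the $c\kappa$-neighborhood of any $m$-plane.
\end{proposition}

\begin{proof}
We work in $\R^{m+1}\subset\R^n$ and take $t=c_0\kappa$ with $c_0$ small. If $\sqrt\delta\ge\varepsilon$, use the Scherk graph
\[
z=t^{-1}\log\frac{\cos ty_1}{\cos ty_2}.
\]
It has $H=0$ and $\mu(B_1)\le(1+Ct^2)\omega_m$. Otherwise use a sphere of radius $1/t$ tangent to $\R^m$ at $0$. It has $|H|=mt$ and
\[
\mu(B_1)=m\omega_m\int_0^1r^{m-1}\Big(1-\frac{t^2r^2}4\Big)^{(m-2)/2}dr\le\omega_m .
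\]
In both cases \eqref{allard} holds. The $m+2$ points of $\Sigma$ lying over $0,\pm\frac\lambda4\mathbf e_1,\frac\lambda4\mathbf e_2,\dots,\frac\lambda4\mathbf e_m$ span an $(m+1)$-simplex of volume at least $ct$. This proves the second assertion. By the Cayley--Menger formula, the squared volume is a polynomial in the squared edge lengths, and it vanishes for points of $\R^m$. So any map into $\R^m$ changes some edge length by at least $ct^2$.
\end{proof}

Next we show that integrality cannot be dropped.

\begin{proposition}
For all $m\ge2$ and $\delta,\varepsilon,r>0$ there is a rectifiable varifold with $\theta\ge1$ satisfying \eqref{allard} such that $\Sigma\cap B_r$ does not embed topologically in $\R^m$.
\end{proposition}

\begin{proof}
Points have zero $m$-capacity in $\R^m$. So there are $\rho\in(0,r/2)$ and $\psi\in C_c^\infty(D_1,[0,1])$ with $\psi=1$ on $D_\rho$, such that $\|\nabla\psi\|_{L^m}$ and the measure of $\operatorname{spt}\psi$ are as small as we wish. Let $u\ge0$ be smooth, small in $C^2$, and positive exactly on $D_{\rho/2}$. Let $V$ be the sum of the plane $\R^m$ with multiplicity one and the graph of $u$ with multiplicity $\psi$. Then $\theta\ge1$ on $\Sigma$, and
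\[
\|H\|_{L^m(\mu)}\le C\big(\|\nabla\psi\|_{L^m}+\|\nabla^2u\|_{L^m}\big).
\]
So \eqref{allard} holds. The two sheets over $\overline D_{\rho/2}$ form a topological $m$-sphere, which does not embed in $\R^m$.
\end{proof}

Finally, we give a version with no smallness assumption on $H$. Let $\Theta_*$ be the infimum of the densities of the stationary integral $m$-cones in $\R^n$ other than multiplicity one planes. By Allard's theorem, $\Theta_*>1$. For results of this type when $m=2$, see \cite{BZ2,RS}.

\begin{corollary}
Let $V$ be an integral $m$-varifold in an open subset of $\R^n$ with $H\in L^m_{\rm loc}(\mu)$. Every $x\in\Sigma$ with
\[
\liminf_{r\to0}\frac{\mu(B(x,r))}{\omega_mr^m}<\Theta_*
\]
has a neighborhood in $\Sigma$ which is the image of a disk under a bi-Lipschitz $W^{2,m}$ map.
\end{corollary}

\begin{proof}
Rescale at $x$ along radii $r_j\to0$ realizing the lower limit. As in Lemma \ref{flatness}, a subsequence converges in $B_1$ to a stationary integral varifold with $0$ in its support. By monotonicity its density at $0$ is less than $\Theta_*$, and so it equals $1$. Hence, for some fixed $s>0$ and all large $j$, Theorem \ref{main} applies in $B(x,sr_j)$.
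\end{proof}

\end{document}
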